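\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cl}{{\mathcal L}}
\newcommand{\GT}{G/\mathrm{Top}}
\newcommand{\p}{\partial}

\title[Compact groups acting on Calabi--Yau manifolds]
{Continuous actions of compact Lie groups \\ on Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Let $q\geq 3$ be an odd integer, $N=2q$, and let $\Phi$ be a non-singular form of degree $N$. For $n\geq 3$ consider the following $n$-dimensional hypersurface in a weighted projective space:
\[
X_n(q)=\begin{cases}
\{z^2+w^q+\Phi(x_1,\dots,x_n)=0\}\subset \PP(1^n,2,q), & n \text{ odd},\\
\{z^2+\Phi(x_0,\dots,x_n)=0\}\subset \PP(1^{n+1},q), & n \text{ even}.
\end{cases}
\]
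The variables $x_i,w,z$ have the weights $1,2,q$. The hypersurface is smooth and avoids the singular points of the ambient space, and its diffeomorphism type does not depend on $\Phi$. It is simply connected and has $b_2=1$ (see Section 2.1).

By adjunction, the canonical bundle of $X_n(q)$ is trivial when $q$ is the least odd integer greater than $n$, and is ample for all larger $q$. In the first case the Ricci-flat K\"ahler metrics have holonomy $SU(n)$: the decomposition theorem \cite{Be} leaves no other option when $b_2=1$. In both cases there are no non-zero holomorphic vector fields.

S.-T. Yau asked whether a compact continuous group can nevertheless act non-trivially by \emph{homeomorphisms} on a Calabi--Yau manifold with finite fundamental group, or on a manifold with negative first Chern class (Problem 2013013; see \cite[\S 1.1]{HLLS}). We show that this happens for irreducible manifolds in every dimension $n\geq 4$, and for every compact Lie group.

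\medskip

{\bf Theorem 1.} {\em For each $n\geq 4$ there is a simply connected projective $n$-fold with holonomy $SU(n)$ and $b_2=1$ on which the circle acts continuously and effectively. The same is true for any given compact Lie group when $n$ is large enough. Both statements also hold with ``ample canonical bundle'' in place of ``holonomy $SU(n)$''.}

\medskip

Every compact Lie group embeds into some $SO(k)$ with $k$ even. Thus Theorem 1 follows from the next result, where for $n=5$ one takes $q=7$ and $q=23$.

\medskip

{\bf Theorem 2.} {\em Let $k\geq 2$ be even. The group $SO(k)$ acts continuously and effectively on $X_n(q)$ in each of the following cases:

{\rm (a)} $n\geq 3k$;

{\rm (b)} $k=2$ and $n=4$;

{\rm (c)} $k=2$, $n=5$, and $q$ is a prime congruent to $7$ modulo $8$.}

\medskip

{\bf Remarks.}
(1) The closest earlier results concern smooth actions. Han, Li, Liu and Shen \cite{HLLS} found smooth circle actions on a Calabi--Yau threefold and on a canonically polarized threefold, both with $b_2=2$. Their examples in higher dimensions are products. C.~Shen \cite{Sh} found a Calabi--Yau threefold with a smooth action of $SO(3)$. To our knowledge, no action of a compact group of positive dimension was known on an irreducible Calabi--Yau manifold of dimension $n>3$. Theorem 1 and \cite{HLLS} together give circle actions on manifolds with holonomy $SU(n)$ for all $n\geq 3$.

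(2) In Theorem 1 one cannot ask for smooth actions. For even $n$ a manifold with holonomy $SU(n)$ is spin and has $\hat A=2$, so by the Atiyah--Hirzebruch theorem \cite{AH} all smooth circle actions on it are trivial. For $n\equiv 1 \bmod 4$ all smooth actions of $SU(2)$ are trivial \cite[Theorem D]{HLLS}.

(3) Dessai and Wiemeler \cite{DW} observed that non-spin complete intersection surfaces carry continuous circle actions. This rests on Freedman's classification and does not apply to K3 surfaces; for those see \cite{HP}. We obtain nothing new for K3 surfaces or other hyperk\"ahler manifolds. We also do not decide whether a manifold with holonomy $SU(n)$, $n\geq 5$ odd, can carry a smooth circle action.

(4) Several ingredients of the proof are classical. Chain polynomials like the one in Section 2 were used by Libgober \cite{Li} and by Barthel and Dimca \cite{BD} to produce singular hypersurfaces without middle homology. Equivariant plumbing is taken from \cite{HM}. The construction of Section 4 is an equivariant and relative form of the inductive construction of homotopy complex projective spaces \cite[\S 14C]{Wa}, \cite[Ch.~8]{MM}. The idea of changing a manifold by changing it near the fixed set of an action is due to Cappell and Weinberger \cite{CW}.

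(5) Section 1 collects what we need from surgery theory. In Section 2 we degenerate $X_n(q)$ to an $SO(k)$-invariant singular hypersurface $M$ which is still a topological manifold, and whose singular locus is small. In Section 3 we write $X_n(q)$ as a connected sum of some manifolds with $SO(k)$-actions and of a manifold $X_0$ homotopy equivalent to $M$. The difference between $X_0$ and $M$ is measured by homology classes of low dimension. Section 4 shows how to realize such classes by equivariant modifications of $M$, and Section 5 completes the proof.

\section{Normal invariants}

Manifolds are topological unless stated otherwise. Let $M$ be a closed oriented simply connected manifold of dimension $2n\geq 6$. A \emph{normal map} is a degree one map $f:X\to M$ of closed manifolds together with a stable isomorphism $TX\cong f^*\xi$ for some bundle $\xi$ over $M$. A homotopy equivalence is a normal map in a natural way. Put $L_{2j}=\ZZ$ for even $j$ and $L_{2j}=\ZZ/2$ for odd $j$. The \emph{surgery obstruction} of $f$ lies in $L_{2n}$. It is one eighth of the signature, or the Arf invariant, of the form on the kernel of $f$ in middle homology. We use the following facts \cite{Br, KS, MM, Wa}.

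\smallskip

(S1) Normal maps are classified up to normal bordism by their \emph{normal invariants} $\eta(f)$ in the abelian group $[M,\GT]$. If $f$ is a homeomorphism over an open set, then $\eta(f)$ is trivial on this set. The restriction of $\eta(f)$ to a submanifold is represented by the transverse preimage of the submanifold.

(S2) If $h$ is a homotopy equivalence and $c$ is a normal map, then $\eta(h\circ c)=\eta(h)+(h^{-1})^*\eta(c)$. (See also \cite{MTW}.)

(S3) The odd homotopy groups of $\GT$ vanish, and the surgery obstruction identifies $\pi_{2j}(\GT)$ with $L_{2j}$ for $j\geq 1$. Adding to a normal invariant the pull-back of $s\in\pi_{2n}(\GT)$ by the degree one map $M\to S^{2n}$ adds $s$ to the surgery obstruction.

(S4) A homotopy equivalence $h:X\to M$ with $\eta(h)=0$ is homotopic to a homeomorphism. A homotopy sphere of dimension at least $5$ is homeomorphic to a sphere.

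\smallskip

We say that $\eta\in[M,\GT]$ has \emph{order at least $2j$} if it lifts to the $(2j-1)$-connected cover of $\GT$. A lift determines a \emph{leading class} in $H^{2j}(M;L_{2j})$. Leading classes add. If a leading class is zero, then by (S3) the order is at least $2j+2$.

\medskip

{\bf Lemma 1.} {\em If $h:X\to M$ is a homotopy equivalence and $\eta(h)$ has order at least $2n$, then $X$ is homeomorphic to $M$.}

\medskip

Indeed, $\eta(h)$ is pulled back from some $s\in\pi_{2n}(\GT)$. By (S3), $s$ is the surgery obstruction of $h$, which is zero. It remains to apply (S4).

\section{A symmetric degeneration}

{\bf 2.1.} Denote by $A$ the smooth locus of the weighted projective space at hand, and by $\cl$ the line bundle $\mathcal O(1)$ on $A$ as well as its restrictions. Let $Y\subset A$ be a compact hypersurface of complex dimension $d$, possibly singular. The circle bundle of $\cl^{-1}$ over $Y$ is the link of the vertex of the affine cone over $Y$. This link is $(d-1)$-connected by \cite[Theorem 5.2]{Mi}, which does not require the singularity to be isolated. Hence
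\begin{equation}\label{conn}
\text{the classifying map } Y\to\CC P^\infty \text{ of } \cl \text{ is } d\text{-connected.}
\end{equation}
If $Y$ is a topological manifold, Poincar\'e duality then shows that its homology is torsion free, and agrees with that of $\CC P^d$ outside the degree $d$.

\medskip

{\bf 2.2.} Let $m\geq 3$ be odd, and $a=N-1$. Put
\[
g(x)=x_1x_2^a+x_2x_3^a+\dots+x_{m-1}x_m^a,\qquad
K=\{z^2+w^q+g(x)=0\}\subset\PP(1^m,2,q).
\]
Let $\hat K\subset\CC^{m+2}$ be the affine cone over $K$.

\medskip

{\bf Proposition 1.} {\em The variety $K$ has only one singular point $P$, at which $x_1$ is the only non-zero coordinate. It is a topological manifold homotopy equivalent to $\CC P^m$, and $\hat K$ is homeomorphic to $\CC^{m+1}$.}

\medskip

{\em Proof.} At a singular point $z=w=0$, and the equations $\p g/\p x_i=0$, $i=1,\dots,m-1$, give successively $x_2=\dots=x_m=0$. Near $P$ the equation of $K$ is $z^2+w^q+g(1,x_2,\dots,x_m)=0$. The last summand is weighted homogeneous of degree $1$ for the weights $\omega_2=1/a$, $\omega_{i+1}=(1-\omega_i)/a$. Therefore the order of its monodromy divides a power of $a$.

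By the Sebastiani--Thom theorem \cite{ST}, each eigenvalue of the monodromy at $P$ has the form $-\zeta\lambda$, where $\zeta^q=1$, $\zeta\neq 1$, and the order of $\lambda$ divides a power of $a$. The numbers $2,q,a$ are pairwise coprime, so the order of $-\zeta\lambda$ is not a prime power. The characteristic polynomial thus takes the value $1$ at $1$, and the link of $P$ is a sphere \cite[Theorem 8.5]{Mi}. So $K$ is a manifold.

Let $\CC^*$ act on $K$ with the weight $(-a)^{m-i}$ on $x_i$ and the weight $0$ on $w,z$. The fixed points are the $m$ coordinate points of the variables $x_i$ and the unique point of $K$ with $x=0$. Hence $\chi(K)=m+1$, and $b_m(K)=0$ by Section 2.1. Since $c_1(\cl)^m[K]=N/2q=1$, the class $c_1(\cl)$ generates the integral cohomology ring. It follows that $K\simeq\CC P^m$, and that the circle bundle of $\cl^{-1}$ over $K$ is a homotopy sphere. The space $\hat K$ is the open cone over this sphere.

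\medskip

{\bf 2.3.} From now on $n,k,q$ are as in Theorem 2, and $X=X_n(q)$. Introduce variables $u=(u_1,\dots,u_k)$ of weight $1$, on which $SO(k)$ acts in the standard way.

For odd $n$ put $m=n-k$, $e=k$, and
\[ M=\{z^2+w^q+g(x)=0\}\subset\PP(1^{m+k},2,q). \]
For even $n$ put $m=n+1-k$, $e=k-1$, and
\[ M=\Bigl\{z^2+\bigl(Q(x)+\textstyle\sum u_b^2\bigr)^q+g(x)=0\Bigr\}\subset\PP(1^{m+k},q), \]
where $Q$ is a general quadratic form in $x_1,\dots,x_m$. In both cases $m\geq 3$ is odd, $M\subset A$ has complex dimension $n$, and $SO(k)$ acts on $M$.

The subvariety $F=M\cap\{u=0\}$ is fixed and has dimension $n-k$. For odd $n$ it equals $K$. For even $n$ it is the section $w=Q(x)$ of $K$. By Bertini's theorem this section is transverse and misses $P$, so that $F$ is a smooth double cover of $\CC P^{n-k}$ branched in degree $N$.

Let $\rho$ be the standard representation of $SO(k)$ in $\RR^k$, and for $j>k$ put
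\[ V_j=\rho\oplus\RR^{j-k}, \]
with the trivial action on the second summand. A fixed point in an $SO(k)$-manifold of dimension $2j$ will be called \emph{regular} if it has a neighborhood equivariantly homeomorphic to $V_j\oplus V_j$. An action with a regular point is effective.

\medskip

{\bf Proposition 2.} {\em

{\rm (i)} $M$ is a topological manifold, and is smooth outside a subvariety $Z$ of complex dimension $e$. For odd $n$ it is homotopy equivalent to $\CC P^n$.

{\rm (ii)} The points of $F\setminus Z$ are regular. In the cases {\rm (a)} and {\rm (b)}, $F\setminus Z$ contains disjoint smoothly embedded copies of $\CC P^1,\dots,\CC P^e$ on which $\cl$ restricts to the hyperplane bundle. In the case {\rm (c)} it contains such a copy of $\CC P^1$.

{\rm (iii)} For even $n$, the positive and negative indices $b^\pm(X)$ of the intersection form of $X$ both exceed $b_n(M)$.}

\medskip

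{\em Proof.} (i) Let $n$ be odd. The locus $(x,w,z)\neq 0$ in $M$ is the vector bundle $\cl\otimes\CC^k$ over $K$, and each chart $u_b=1$ is $\hat K\times\CC^{k-1}$. So $M$ is a manifold by Proposition 1. It is the quotient of a sphere by a free circle action, and hence a homotopy $\CC P^n$. It is smooth outside $Z=\{x_2=\dots=x_m=w=z=0\}\cong\CC P^k$.

For even $n$, view $M$ as the hypersurface $w=Q(x)+\sum u_b^2$ in the space $((\hat K\times\CC^k)\setminus 0)/\CC^*$. It is smooth along $F$ by transversality. A point with $u\neq 0$ can be moved by $SO(k)$ to a point with $u_1u_2\neq 0$. There we put $u_1=1$ and solve the equation for $u_2$, which identifies $M$ locally with $\hat K\times\CC^{k-2}$. Thus $M$ is a manifold, and its singular points lie on a quadric $Z$ in the same linear space $\CC P^k$ as before.

(ii) Near $F\setminus Z$ the action is smooth, and the normal bundle is $\cl\otimes_\RR\rho$. This gives the first statement. By (\ref{conn}), there is a map $\CC P^i\to F$ pulling $\cl$ back to the hyperplane bundle whenever $2i\leq n-k$. If $2i<n-k$ for all $i$ involved, general position turns these maps into disjoint embeddings which miss $P$. The strict inequality holds in the case (c). It holds in the case (a) too: either $n$ is odd, $n>3k$ and $i\leq k$, or $n$ is even and $i<k$.

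In the case (b) we have $e=1$, and $F$ is a double plane. Up to a diffeomorphism preserving $\cl$, we may take its equation to be $z^2=(x_1^q+x_2^q)^2+x_3\Psi(x)$, with $\Psi$ general of degree $N-1$. The curve $x_3=0$, $z=x_1^q+x_2^q$ is then the required sphere.

(iii) Let $d\geq 2$ be even, and consider a smooth double cover of $\CC P^d$ branched in degree $N$. By the residue description of Hodge structures \cite{St}, applied to the Fermat equation, its primitive Hodge number $h^{d-p,p}$ counts the tuples
\[ (a_0,\dots,a_d)\in\{1,\dots,N-1\}^{d+1}\quad\text{with}\quad \sum a_i=(p+1)N-q. \]
In particular the primitive middle Betti number is $((N-1)^{d+1}+1)/N$.

Take $d=n$. By the Hodge--Riemann relations, the sign contributed by a tuple to the intersection form depends only on $\sum a_i$ modulo $2N$, and the two possible residues give opposite signs. The sum of the last three entries takes $3N-5\geq 2N$ consecutive values. So any choice of the first $n-2$ entries can be completed to a tuple of either sign, and $b^\pm(X)\geq (N-1)^{n-2}$.

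On the other hand, the fixed set in $M$ of a generic circle in $SO(k)$ consists of $F$ and of the $k$ isotropic eigenlines in the space of the variables $u$. Hence $\chi(M)=\chi(F)+k$, and by Section 2.1
\[ b_n(M)=b_{n-k}(F)\leq\frac{(N-1)^{n-1}+1}{N}+1. \]
The right hand side is less than $(N-1)^{n-2}$, because the difference equals $((N-1)^{n-2}-1)/N-1$, which is at least $3$.

\medskip

{\bf 2.4.} Adding to the equation of $M$ a small multiple of a general form of degree $N$ in $(x,u)$, we obtain a copy of $X$ close to $M$.

\medskip

{\bf Proposition 3.} {\em There is an $n$-connected normal map $r:X\to M$ with $r^*\cl\cong\cl$ such that $\eta(r)$ has order at least $2(n-e)$.}

\medskip

{\em Proof.} Let $O\subset M$ be the complement of a closed regular neighborhood of $Z$. Its closure is a compact subset of the smooth part of $M$. Being a manifold, $M$ is a retract of a neighborhood in $A$. We choose the retraction so that near the closure of $O$ it is the projection of a tubular neighborhood. If the perturbation is small enough, the retraction restricts to a map $r:X\to M$ which is a diffeomorphism over $O$, and which is homotopic in $A$ to the inclusion of $X$. Thus $r$ has degree one, $r^*\cl\cong\cl$, and $TX$ is stably the pull-back of $\xi=(TA-\cl^{N})|_M$.

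By (\ref{conn}) both manifolds are simply connected, and $r$ is an isomorphism on homology in degrees below $n$. A degree one map is surjective on homology, so $r$ is $n$-connected.

By (S1), $\eta(r)$ factors through the mapping cone of $O\subset M$. This cone is simply connected, and $H_d(M,O)\cong H^{2n-d}(Z)=0$ for $d<2(n-e)$. The claim about the order follows.

\section{Equivariant plumbing}

{\bf 3.1.} Let $j>k$, so that $j\geq 3$, and let $S$ be the unit sphere in $V_j\oplus\RR$. The fixed set of $SO(k)$ in $S$ is a sphere of positive dimension. Over each fixed point, both of the equivariant bundles $TS$ and $S\times V_j$ have the fiber $V_j$. Therefore the disc bundles of any number of copies of these two bundles can be plumbed equivariantly along any tree. The plumbing is done at distinct fixed points by interchanging the factors of $D(V_j)\times D(V_j)$.

If the resulting intersection form is unimodular, the boundary is a homotopy sphere. Attaching the cone over the boundary, we get a closed manifold with a continuous action of $SO(k)$. We call it, with either orientation, a \emph{closed plumbing}. It has regular points away from the core spheres.

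The connected sum of two $SO(k)$-manifolds at regular points is again an $SO(k)$-manifold with regular points. This is so for any choice of orientations, since $V_j\oplus V_j$ has an equivariant reflection.

\medskip

{\bf 3.2.} Closed plumbings account for all of the middle homology lost under $r$.

\medskip

{\bf Proposition 4.} {\em The manifold $X$ is the connected sum of several closed plumbings and of a manifold $X_0$. There is a homotopy equivalence $h:X_0\to M$ such that $\eta(r)-\eta(h)$ has order at least $2n$.}

\medskip

{\em Proof.} The kernel $\Lambda$ of $r$ on $H_n(X)$ is a unimodular lattice, and is isomorphic to $\pi_{n+1}(r)$. For odd $n$ it is a sum of symplectic planes. For even $n$ it is even, because $r$ is a normal map, and indefinite by Proposition 2(iii). It is then a sum of hyperbolic planes and of copies of $\pm E_8$. Choose the standard basis in each summand.

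The basis vectors are represented by spheres which are null-homotopic in $M$. Since $X$ is simply connected and $n\geq 3$, Whitney's trick makes them smoothly embedded, with geometric intersections equal to the algebraic ones. Their normal bundles are stably trivial, since $TX$ is pulled back from $M$. A stably trivial bundle of rank $n$ over $S^n$ is a multiple of $TS^n$. For odd $n$ it is trivial or isomorphic to $TS^n$. For even $n$ it is determined by its Euler number, which in our case is $0$ or $\pm 2$. Thus the spheres of each summand have a neighborhood which is, up to orientation, one of the plumbings of Section 3.1 with $j=n$.

Let $c:X\to X_0$ collapse each of these neighborhoods to a point. Then $X$ is the required connected sum. The map $r$ is null-homotopic on each neighborhood, so $r\simeq h\circ c$ for some $h$. This $h$ is a homology isomorphism of simply connected manifolds. Finally, $c$ is a normal map for the bundle $h^*\xi$, and is a homeomorphism outside finitely many points of $X_0$. So $\eta(c)$ has order at least $2n$, and we apply (S2).

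\section{Modifications along the fixed set}

{\bf 4.1.} In this section $M$ denotes any closed oriented simply connected manifold of dimension $2n$ with a continuous action of $SO(k)$. Let $i\geq 1$ and $j=n-i>k$. Suppose that a pointwise fixed copy of $\CC P^i$ in $M$ has a neighborhood which is an equivariant vector bundle $E\to\CC P^i$ with the fiber $V_j\oplus V_j$.

\medskip

{\bf Proposition 5.} {\em For any $s\in L_{2j}$ there exist a closed $SO(k)$-manifold $M'$ and a homotopy equivalence $\psi:M'\to M$ with the following properties. The map $\psi$ is an equivariant homeomorphism over the complement of a compact subset of $E$. Its normal invariant has order at least $2j$, with a leading class Poincar\'e dual to $s\,[\CC P^i]$.}

\medskip

The map $\psi$ is not claimed to be equivariant elsewhere. The proof occupies the rest of this section.

We may assume $s\neq 0$. For even $j$, take the connected sum of $|s|$ closed $E_8$-plumbings of tangent bundles, oriented so that the signature is $8s$. For odd $j$, take the closed plumbing of two tangent bundles. In either case remove an open round disc about a regular point, and call the result $W$. It is a $(j-1)$-connected $SO(k)$-manifold, and $\p W$ is the unit sphere in $V_j\oplus V_j$. The core spheres $S_1,\dots,S_t$ form a basis of $H_j(W)$. Each of them is invariant, and has the equivariant normal bundle $TS$.

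Denote by $E_l$ the restriction of $E$ to $\CC P^l\subset\CC P^i$, and by $D(E_l)$ and $S(E_l)$ its disc and sphere bundles. We write $\cl$ for the hyperplane bundle on $\CC P^l$ and for its pull-backs to these spaces, with the natural action of $SO(k)$. For $l=0,\dots,i$ we shall construct:

\smallskip

-- a compact $SO(k)$-manifold $U_l$ with $\p U_l=S(E_l)$;

-- a map $f_l:U_l\to D(E_l)$ which is the identity on the boundary, and is a homotopy equivalence if $l\geq 1$;

-- an action of $SO(k)$ on $\cl_l=f_l^*\cl$ extending the natural one over $\p U_l$.

\smallskip

We start with $U_0=W$, any extension $f_0$ of the identity, and the trivial equivariant line bundle.

\medskip

{\bf 4.2. The induction step.} Write $\CC P^l=T\cup B$, where $T$ is the disc bundle of $\cl$ over $\CC P^{l-1}$ and $B$ is a ball. Then $D(E_l)|_T$ is the disc bundle of $\cl$ over $D(E_{l-1})$. Accordingly, we decompose the disc bundle of radius $2$ in $E_l$ into three pieces:
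\[ D(E_l)|_T\ \cup\ \bigl(S(E_l)\times[1,2]\bigr)\ \cup\ D(E_l)|_B . \]
The last piece is a ball of dimension $2l+2j$.

Replace the first piece by the disc bundle $D(\cl_{l-1})$ over $U_{l-1}$, keep the second one, and omit the third. We obtain an $SO(k)$-manifold $R$, whose boundary consists of $S(E_l)\times\{2\}$ and of
\[ \Sigma=S(\cl_{l-1})\cup S(E_l)|_B . \]
The bundle map over $f_{l-1}$, together with the identity on the collar, maps $R$ to the union of the first two pieces. It maps $\Sigma$ to the boundary of the ball $D(E_l)|_B$.

Below we find a compact $SO(k)$-manifold $C$ with $\p C=\Sigma$. We then put $U_l=R\cup_\Sigma C$, extend the map over $C$ with values in the ball, and rescale the radius. This defines $f_l$.

\smallskip

{\em The case $l\geq 2$.} Since $f_{l-1}$ is a homotopy equivalence, so is the map from $\Sigma$ to the boundary of the ball. Thus $\Sigma$ is a sphere, and we take for $C$ the cone over $\Sigma$. The map $f_l$ is a homotopy equivalence on each piece and on their intersections, and hence on $U_l$.

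\smallskip

{\em The case $l=1$.} Here $D(\cl_0)=D^2\times W$, and $\Sigma$ is obtained by gluing $B\times S^{2j-1}$ to $S^1\times W$. By van Kampen's theorem and excision, $\Sigma$ is $(j-1)$-connected and $H_j(\Sigma)\cong H_j(W)$.

Choose distinct points $\theta_1,\dots,\theta_t\in S^1$. The spheres $\{\theta_b\}\times S_b$ are disjoint and invariant, and they form a basis of $H_j(\Sigma)$. Each has the equivariant normal bundle
\begin{equation}\label{frame}
TS\oplus\RR\cong S\times(V_j\oplus\RR).
\end{equation}
Using (\ref{frame}), attach along each sphere the equivariant handle $D(V_j\oplus\RR)\times D(V_j\oplus\RR)$. In dimension $2j+1$, surgery on a primitive class preserves $(j-1)$-connectedness and divides $H_j$ by this class \cite[\S 5]{KM}. So these surgeries turn $\Sigma$ into a homotopy sphere. We take for $C$ the union of their trace and of the cone over this sphere.

Let us check that $f_1$ is a homotopy equivalence. The union of $D^2\times W$ with the handles is contractible. Up to homotopy, $U_1$ is obtained from its boundary by attaching this union along $D^2\times S^{2j-1}$, and then a cell of dimension $2j+2$. Hence $U_1$ is simply connected, and $H_*(U_1,\p U_1)$ is $\ZZ$ in the degrees $2j$ and $2j+2$, and zero otherwise. The pair $(D(E_1),S(E_1))$ has the same homology. The map $f_1$ has degree one, so it is surjective on these groups, and therefore bijective. The five lemma and Whitehead's theorem finish the check.

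\smallskip

{\em The line bundle.} On $D(\cl_{l-1})$ the bundle $\cl_l$ is the pull-back of $\cl_{l-1}$, and on the collar it is $\cl$. So it already carries an action over $R$. In both cases above $\Sigma$ is $2$-connected. Thus $\cl_l|_\Sigma$ is trivial, its trivialization is unique up to homotopy, and the action on it is given by a continuous cocycle $\gamma:SO(k)\times\Sigma\to U(1)$.

Choose a fixed point $p_0\in S(E_l)|_B$. Then $\gamma(g,p_0)=1$ for all $g$. Since $\Sigma$ is simply connected, $\gamma=e^{\sqrt{-1}\beta}$ for a unique continuous real function $\beta$ with $\beta(g,p_0)=0$. By uniqueness $\beta$ is a cocycle too. Averaging it over $SO(k)$ shows that it is a coboundary. Therefore $\cl_l|_\Sigma$ is equivariantly trivial, and the action extends over $C$.

\medskip

{\bf 4.3. The normal invariant.} Define $M'$ by replacing $D(E)\subset M$ with $U_i$, and let $\psi$ be $f_i$ extended by the identity. Then $\eta(\psi)$ is pulled back from the Thom space $D(E)/S(E)$, which is $(2j-1)$-connected. So the order is at least $2j$, and a leading class is the Thom class multiplied by the restriction of the normal invariant to the bottom sphere.

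By construction $f_i$ is transverse to the fiber over $\CC P^0$, and the preimage is $W$ with a collar. We have to show that the normal map $W\to D^{2j}$ induced by $f_1$ has the surgery obstruction $s$. For even $j$ this is the definition of $W$.

Let $j$ be odd. The normal map gives a stable framing of $W$, which we may compute in the parallel fiber $\{\theta_b\}\times W$. This fiber and the $b$-th handle are both mapped into the ball $D(E_1)|_B$. Hence along $S_b$ the framing is the one that extends over the handle. In other words, it induces the stable trivialization (\ref{frame}) of the normal bundle of $S_b$ in $W$.

The value of the quadratic form on $S_b$ is the obstruction in $\pi_j(SO/SO(j))=\ZZ/2$ to destabilizing this trivialization \cite[Ch.~IV]{Br}. The obstruction is represented by the position of the summand $\RR$ in (\ref{frame}), that is, by the identity map of $S^j=SO(j+1)/SO(j)$. It is therefore non-zero. The form equals $1$ on both vectors of the symplectic basis $S_1,S_2$, and its Arf invariant is $1$. This proves Proposition 5.

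\section{Proof of Theorem 2}

{\bf 5.1.} We return to the hypersurface $M$ of Section 2.3 and to the homotopy equivalence $h:X_0\to M$ of Proposition 4. Put $e'=e$ in the cases (a) and (b), and $e'=1$ in the case (c). Then
\begin{equation}\label{order}
\eta(h)\ \text{has order at least}\ 2(n-e').
\end{equation}
In the cases (a) and (b) this follows from Propositions 3 and 4. The case (c) is treated in Section 5.2.

By Proposition 2(ii), $M$ contains fixed copies of $\CC P^i$, $1\leq i\leq e'$. They have disjoint equivariant tubular neighborhoods, with the fibers $V_{n-i}\oplus V_{n-i}$. Note that $n-i>k$ and $2i<n$ in all cases. By (\ref{conn}), $\CC P^i$ generates $H_{2i}(M)\cong\ZZ$, and the odd homology of $M$ vanishes below the degree $n$. Thus every class in $H^{2j}(M;L_{2j})$, $j=n-i$, is dual to $s\,[\CC P^i]$ for some $s\in L_{2j}$.

Apply Proposition 5 with $i=e'$, choosing $s$ so that $\eta(\psi)$ and $\eta(h)$ have the same leading class. By (S2), the homotopy equivalence $\psi^{-1}\circ h:X_0\to M'$ has the normal invariant $\psi^*(\eta(h)-\eta(\psi))$, whose order is at least $2(n-e'+1)$. The remaining projective spaces lie in $M'$ with unchanged neighborhoods, and still generate its homology in their dimensions. So we may repeat the step for $i=e'-1,\dots,1$.

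We arrive at an $SO(k)$-manifold $M''$ with regular points, and at a homotopy equivalence $X_0\to M''$ whose normal invariant has order at least $2n$. By Lemma 1, $X_0$ is homeomorphic to $M''$. By Proposition 4, $X$ is homeomorphic to a connected sum of $M''$ and of closed plumbings. Forming this sum at regular points, we obtain an effective continuous action of $SO(k)$ on $X$.

\medskip

{\bf 5.2. Dimension five.} It remains to prove (\ref{order}) in the case (c). Here $m=3$ and $e=2$, so $\eta(r)$ has order at least $6$. Let $s\in H^6(M;\ZZ/2)=\ZZ/2$ be a leading class. We claim that $s=0$. Then $\eta(r)$ and $\eta(h)$ have order at least $8$, as required.

The function
\[ y=\bar w^{(q-1)/2}z\,\bigl(|w|^{1/2}+|z|^{1/q}\bigr)^{2-2q}, \]
extended by $0$ at $w=z=0$, is continuous and homogeneous of weight $1$. (It is a normalization of a component of Petrie's map \cite{Pe}.) The sections $x_1,x_2,x_3,y,u_1,u_2$ of $\cl$ have no common zeros on $M$ or on $X$. They define a homotopy equivalence $f_M:M\to\CC P^5$ and a map $f_X:X\to\CC P^5$ homotopic to $f_M\circ r$.

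Both maps are transverse to $\CC P^3=\{u=0\}$. The preimage in $M$ is $K$, which is mapped by a homotopy equivalence. The preimage in $X$ is a smooth threefold
\[ Y=\{z^2+w^q+\Phi(x_1,x_2,x_3)=0\}. \]
Restrict the equality $\eta(f_X)=\eta(f_M)+(f_M^{-1})^*\eta(r)$ to $\CC P^3$. By (S1) and (S3), $s$ equals the Arf invariant of the normal map $Y\to\CC P^3$. The bundle data of this map come from the Euler sequence and adjunction:
\begin{equation}\label{euler}
TY\oplus\CC\oplus\cl^{N}\cong\cl^{\oplus 3}\oplus\cl^2\oplus\cl^q .
\end{equation}

Let $\mu$ be the corresponding quadratic form on $H=H_3(Y;\ZZ/2)$. Its value on an embedded $3$-sphere is determined by the stable framing of $TY$ obtained from (\ref{euler}) and from a trivialization of $\cl$ on the sphere, which is unique up to homotopy. Let $\sigma$ be the automorphism of $Y$ multiplying $w$ by a primitive $q$-th root of unity. It lifts to $\cl$, and changes (\ref{euler}) only by a scalar on the summand $\cl^2$. This change is homotopic to the identity, so $\sigma$ preserves $\mu$.

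The quotient $Y/\sigma$ is $\PP(1,1,1,q)$, which has no odd rational homology, and $H_3(Y;\ZZ)$ is torsion free. Hence $1+\sigma+\dots+\sigma^{q-1}=0$ on $H$.

Since $q\equiv 7\bmod 8$ is prime, $2$ is a square modulo $q$ and $-1$ is not. Therefore $1+t+\dots+t^{q-1}$ factors over $\ZZ/2$ into coprime polynomials $\varphi_+\varphi_-$, where the roots of $\varphi_-$ are the inverses of the roots of $\varphi_+$. Thus $H=H_+\oplus H_-$, where $H_\pm=\ker\varphi_\pm(\sigma)$.

The operator adjoint to $\varphi_\pm(\sigma)$ is $\varphi_\pm(\sigma^{-1})$, and it is invertible on $H_\pm$. So both $H_+$ and $H_-$ are isotropic, and have half the dimension of $H$. On $H_+$ the form $\mu$ is then linear, and for $v\in H_+$
\[ \mu(v)=q\,\mu(v)=\mu(v+\sigma v+\dots+\sigma^{q-1}v)=0. \]
A quadratic form vanishing on a subspace of half the dimension has zero Arf invariant. Hence $s=0$, and the proof of Theorems 1 and 2 is complete.

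\begin{thebibliography}{99}

\bibitem{AH} M. Atiyah, F. Hirzebruch, {\em Spin-manifolds and group actions.} In: Essays on Topology and Related Topics, Springer, 1970, 18--28.

\bibitem{BD} G. Barthel, A. Dimca, {\em On complex projective hypersurfaces which are homology-$\PP_n$'s.} In: Singularities (Lille, 1991), London Math. Soc. Lecture Note Ser. 201, 1994.

\bibitem{Be} A. Beauville, {\em Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle.} J. Differential Geom. 18 (1983), 755--782.

\bibitem{Br} W. Browder, {\em Surgery on simply-connected manifolds.} Springer, 1972.

\bibitem{CW} S. Cappell, S. Weinberger, {\em Replacement of fixed sets and of their normal representations in transformation groups of manifolds.} In: Prospects in Topology, Ann. of Math. Stud. 138, 1995.

\bibitem{DW} A. Dessai, M. Wiemeler, {\em Complete intersections with $S^1$-action.} arXiv:1108.5327.

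\bibitem{HLLS} F. Han, P. Li, K. Liu, Y. Shen, {\em Compact Lie group actions on Calabi--Yau and canonically polarized manifolds.} arXiv:2612.03214.

\bibitem{HM} F. Hirzebruch, K. H. Mayer, {\em $O(n)$-Mannigfaltigkeiten, exotische Sph\"aren und Singularit\"aten.} Lecture Notes in Math. 57, Springer, 1968.

\bibitem{HP} W. Huck, V. Puppe, {\em Circle actions on $4$-manifolds II.} Arch. Math. 71 (1998).

\bibitem{KM} M. Kervaire, J. Milnor, {\em Groups of homotopy spheres I.} Ann. of Math. 77 (1963), 504--537.

\bibitem{KS} R. Kirby, L. Siebenmann, {\em Foundational essays on topological manifolds, smoothings, and triangulations.} Ann. of Math. Stud. 88, 1977.

\bibitem{Li} A. Libgober, {\em A geometrical procedure for killing the middle dimensional homology groups of algebraic hypersurfaces.} Proc. Amer. Math. Soc. 63 (1977).

\bibitem{MM} I. Madsen, R. J. Milgram, {\em The classifying spaces for surgery and cobordism of manifolds.} Ann. of Math. Stud. 92, 1979.

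\bibitem{MTW} I. Madsen, L. Taylor, B. Williams, {\em Tangential homotopy equivalences.} Comment. Math. Helv. 55 (1980), 445--484.

\bibitem{Mi} J. Milnor, {\em Singular points of complex hypersurfaces.} Ann. of Math. Stud. 61, 1968.

\bibitem{Pe} T. Petrie, {\em Exotic $S^1$ actions on $CP^3$ and related topics.} Invent. Math. 17 (1972), 317--327.

\bibitem{ST} M. Sebastiani, R. Thom, {\em Un r\'esultat sur la monodromie.} Invent. Math. 13 (1971), 90--96.

\bibitem{Sh} C. Shen, {\em A Calabi--Yau threefold with a smooth effective $SO(3)$ action.} arXiv:2612.43211.

\bibitem{St} J. Steenbrink, {\em Intersection form for quasi-homogeneous singularities.} Compositio Math. 34 (1977), 211--223.

\bibitem{Wa} C. T. C. Wall, {\em Surgery on compact manifolds.} 2nd ed., Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
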